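\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\NS}{NS}
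\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Schur's Lemma and Bridgeland Moduli Spaces]{Schur's Lemma Characterizes Bridgeland Moduli Spaces on K3 and Abelian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the projectivity of Bridgeland moduli spaces on K3 and abelian surfaces. Any smooth projective family of complexes which satisfies Schur's lemma and has the expected dimension $v^2+2\geq4$ is the universal family on a moduli space of Bridgeland stable objects. There is no restriction on the Picard number, and the complexes are not assumed to lie in a common heart.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a complex projective K3 or abelian surface and let $v$ be a Mukai vector with $v^2>0$. When $v$ is primitive and $\sigma$ is a generic stability condition in Bridgeland's component $\Stab^\dagger(X)$, the $\sigma$-stable objects of class $v$ form a smooth projective variety of dimension $v^2+2$. Arcara and Bertram \cite{AB} constructed examples by Mukai flops. Maciocia and Meachan \cite{MM} used Fourier--Mukai transforms to prove projectivity for the classes of twisted ideal sheaves on a principally polarized abelian surface of Picard number one. The general case is in \cite{MYY} and \cite{BMa}, and projectivity has now been extended far beyond these surfaces \cite{Proj,NTT}. By \cite{BMb} and \cite{Y16}, wall-crossing also produces all the minimal models of these spaces.

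Each of these results begins with a stability condition. Here we ask whether $D(X)$ contains any projective moduli spaces which stability conditions miss. Whatever notion of stability one uses, stable objects of the same phase obey Schur's lemma, so we take that as our definition. A \emph{Schur family} of class $v$ is a connected smooth projective variety $M$ of dimension $v^2+2$, together with a complex $\EE$ on $M\times X$, possibly twisted by a Brauer class on $M$, whose members $E_x$ have class $v$ and satisfy
\[
\Ext^{<0}(E_x,E_y)=0,\qquad
\Hom(E_x,E_y)=\begin{cases}\C&x=y,\\0&x\neq y.\end{cases}
\]
Our main result, Theorem \ref{t:main}, is that \emph{every Schur family with $v^2>0$ is a moduli space of Bridgeland stable objects with its universal family}. The stability condition lies in $\Stab^\dagger(X)$, after applying an autoequivalence if $X$ is a K3 surface. Except when $X$ is abelian and $v^2=2$, its central charge can be read off from an ample class on $M$. This is a converse to the Positivity Lemma of \cite{BMa}.

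For $v^2=0$ the hypothesis is the familiar criterion for $\EE$ to define a derived equivalence \cite{Br99}, so the theorem extends that criterion to families of any dimension. A compact component of a moduli space of stable sheaves is known to be the whole space \cite{Muk87,KLS}, but there stability is assumed. The results on minimal models identify a variety and say nothing about other families of objects which it might carry. The nearest analogue we know is for curves, where Weissmann and Zhang \cite{WZ} show that the semistable bundles form the unique maximal open substack whose good moduli space is a scheme. We need no information about the other components of the stability manifold of a K3 surface, for which see \cite{Comp}.

The proof has two parts. We first apply a Fourier--Mukai transform to make the rank large, and then deform $X$ to a twisted surface of Picard number one and very large degree. There every member of the deformed family is a stable bundle, up to shift. The use of twisted deformations to remove spherical objects goes back to \cite{HMS}, and the passage through surfaces of higher Picard number to \cite{OG,Y01}. In this way the given family and a Bridgeland family become two limits of the same family.

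The second part compares the limits. On a K3 surface they really can differ, for instance by the square of a spherical twist. We use Bochner's principle to show that their relative Ext complexes on $M\times M$ are nevertheless isomorphic, compatibly with composition. Markman and Mehrotra \cite{MaMe} observed, for moduli of stable sheaves, that these data recover $D(X)$, and their method then supplies the autoequivalence. On an abelian surface we use the action of $X\times\hat X$ instead.

We do not treat singular moduli spaces, or the case $v^2=-2$ of a single spherical object.

\section*{Notation}
\begin{tabbing}
$\widetilde H$, $\Lambda$\hspace{1.6cm}\= the Mukai lattice $H^{\mathrm{ev}}(X,\Z)$ and its algebraic part\\
$v(E)$\> the Mukai vector, so that $\langle v(E),v(F)\rangle=-\chi(E,F)$\\
$\pt$\> the Mukai vector of a skyscraper sheaf\\
$v^\perp$\> the orthogonal complement of $v$ in $\widetilde H$\\
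$r$, $\xi$, $2n$\> the rank of $v$, its first Chern class, and $v^2+2$\\
$\Spl(X)$\> the algebraic space of objects $E$ with $\End E=\C$, $\Ext^{<0}(E,E)=0$\\
$J$\> the group $X\times\hat X$, acting on $D(X)$ when $X$ is abelian
\end{tabbing}
Functors are derived, and $v^2>0$ throughout.

\section{Stability Conditions and Schur Families}

A family $\EE$ of class $v$ over $M$ has a Mukai homomorphism
\[
\theta:v^\perp\to H^2(M,\Q),\qquad
\theta(u)=-\bigl[p_{M*}\bigl(\ch(\EE)\sqrt{\td_X}\,u^\vee\bigr)\bigr]_{H^2},
\]
defined through a quasi-universal family when $\EE$ is twisted. It is a morphism of Hodge structures and is compatible with derived equivalences. On a curve $R\subset M$ we have $\theta(u)\cdot R=\langle u,v(p_{X*}\EE|_{R\times X})\rangle$. We shall use two known theorems.

\begin{thm}[\cite{Br08,Toda,MYY,BMa,Y16}]\label{t:known}
Let $v$ be primitive. There are a component $C^+$ of $\{w\in\Lambda_\R: \langle w,v\rangle=0,\ w^2>0\}$ and a locally finite set of hyperplanes in $C^+$ with the following property. If $w\in C^+$ is \emph{generic}, meaning that it lies on none of them, there is $\sigma_w\in\Stab^\dagger(X)$ with central charge
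\[Z_w=\langle iw-v/v^2,\,-\,\rangle.\]
The $\sigma_w$-semistable objects of class $v$ and phase $1$ are stable and form a Schur family $M_w$, which is unchanged by small perturbations of $w$. The class $\theta(w)$ has positive degree on every curve in $M_w$.
\end{thm}

\begin{thm}[\cite{OG,Y01,KLS}]\label{t:sheaves}
Let $r>0$ and fix a polarization which is general for $v$. The stack of Gieseker semistable sheaves of class $v$ is non-empty and irreducible, and the stable sheaves are dense in it. Suppose $v$ is primitive, and let $M$ be the moduli space.
\begin{enumerate}
\item If $X$ is a K3 surface, $M$ is deformation equivalent to $\Hilb^nX$ and $\theta$ is an isometry onto $H^2(M,\Z)$. In this case we put $K=M$.
\item If $X$ is abelian and $v^2\geq4$, then $b_1(M)=8$ and
\[H^2(M,\Q)=\theta(v^\perp_\Q)\oplus\textstyle\bigwedge^2H^1(M,\Q).\]
The Albanese fibre $K$ is irreducible symplectic, and its Beauville--Bogomolov form pulls back under $\theta$ to a positive multiple of the Mukai pairing.
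\end{enumerate}
\end{thm}

When $v^2=4$ in (2), $K$ is a K3 surface. The assertions are then immediate for $\Hilb^2X\times\hat X$, and the deformations and Fourier--Mukai transforms which reduce to that case in \cite{Y01} respect $\theta$.

For $X$ abelian, the determinants of an object $F$ and of its Fourier--Mukai transform give a point $a(F)\in X\times\hat X$, once an origin is chosen for each Mukai vector. A standard computation (see \cite[\S4]{Y01}) shows that, if $v(F)\neq0$,
\begin{equation}\label{e:det}
\dim\{a(gF):g\in J\}=\begin{cases}4&v(F)^2\neq0,\\2&v(F)^2=0.\end{cases}
\end{equation}

Given a Schur family, let $W$ be the relative Ext complex on $M\times M$, with fibre $\RHom(E_x,E_y)$ at $(x,y)$. The next lemma applies equally to twisted surfaces. For stable sheaves, part (2) is in \cite{Mar20}.

\begin{lemma}\label{l:basic}
Let $(M,\EE)$ be a Schur family.
\begin{enumerate}
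\item $M$ is open in $\Spl(X)$, and Serre duality on $T_xM=\Ext^1(E_x,E_x)$ defines a symplectic form $\omega$.
\item Away from the diagonal $\Delta$ we have $W=V[-1]$, with $V$ locally free of rank $v^2$. On the blow-up of $\Delta$, the bundle $V$ has a locally free extension whose restriction to the exceptional divisor $\PP(T_M)$ is $N=\ell^\perp/\ell$. Here $\ell$ is the tautological line.
\item If $X$ is abelian, $M$ is preserved by $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $\Spl(X)$ is smooth and symplectic of dimension $v^2+2$ at the points in question \cite{Lieb,Ina}. The classifying map of $\EE$ is injective, so it is an open immersion.

For $x\neq y$, Serre duality leaves only $\Ext^1(E_x,E_y)$. Near $(x,x)$ we can represent $W$ by free modules of ranks $1,2n,1$, with differentials vanishing on $\Delta$. Their derivatives in a normal direction $\eta\in T_xM$ are Yoneda multiplication by $\eta$, that is, $1\mapsto\eta$ and $\pm\omega(\eta,-)$. So the entries of each differential generate the ideal of $\Delta$. On the blow-up, divide the differentials by an equation of the exceptional divisor. The result is a monad, and its cohomology is the required extension. Intrinsically, it is $\cH^1$ of the pullback of $W$, modulo torsion.

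Finally, $M$ is open and compact, so it is preserved by a neighbourhood of the identity in $J$, and hence by $J$.
\end{proof}

\section{Deforming the Families}\label{s:deform}

Suppose that $r>0$ and let $H$ be a primitive ample class. Choose a family $\X$ of $H$-polarized surfaces over a smooth algebraic curve, with $X_0=X$ and $\NS(X_t)=\Z H$ for very general $t$. After an \'etale base change, the gerbe of $r$-th roots of a line bundle of class $\xi$ extends to a $\mu_r$-gerbe on $\X$. Objects on $X_t$ will always be twisted by this gerbe. On $X_0$ they are identified with ordinary objects.

We work over a small disc $B$ about $0$, which we shrink freely, and identify the cohomology groups of the fibres. A twisted object $F$ has an integral Mukai vector $v(F)=e^{\xi/r}\ch(F)\sqrt{\td}\in\widetilde H$ (see \cite{HS,Y06}), which is the usual one at $t=0$. Put
\[c(u)=c_1(u)-\rk(u)\,\xi/r\qquad\text{for }u\in\widetilde H_\R.\]
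Then $c(v)=0$, and $c(F):=c(v(F))$ lies in $\frac1r\NS(X_t)$.

The gerbe has trivial Brauer class on $X_t$ whenever a class in $\xi+rH^2(X,\Z)$ is of type $(1,1)$. We then call $X_t$ \emph{untwisted}. Such fibres are dense in $B$, and so are the fibres of Picard number at least two. Indeed, the period map is not constant, so the union of the spaces $H^{1,1}(X_t,\R)$ over any non-empty open subset of $B$ contains an open cone in $H^2(X,\R)$ (see \cite[Proposition 5.20]{Voi} and its proof). If $X$ has Picard number one, then $\xi\in\Z H$ and every fibre is untwisted.

\begin{lemma}\label{l:deform}
A Schur family $(M,\EE)$ on $X$ extends to a smooth proper family $\M\to B$ whose fibres $M_t$ are Schur families on $X_t$. Every member $E$ of these families satisfies $\sum_i\rk\cH^i(E)\leq C$, where $C$ depends only on $\EE$.
\end{lemma}

\begin{proof}
The relative space of simple objects is smooth over the base along $M$. This is because the trace identifies $\Ext^2(E_x,E_x)$ with $H^2(\OO_X)$ and takes the obstruction class to that of the determinant, which is numerically trivial on the gerbe. See also \cite[Theorem 1.4]{Perry}.

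Cover $M$ by finitely many analytic charts of this relative space. Over their overlaps in $M$ there are unique germs of gluing isomorphisms. Since $M$ is compact, we can shrink the charts and glue them to a smooth proper family $\M\to B$ which carries a twisted universal complex.

Schur's lemma persists near the diagonal by the local description of $W$ in Lemma \ref{l:basic}. It persists elsewhere by semicontinuity and compactness. Each $M_t$ is K\"ahler. It is also Moishezon, since rational functions on the space of simple objects pull back to it. So $M_t$ is projective. The twist is torsion because $r\neq0$, and so the family on $M_t$ is algebraic by GAGA.

For $C$ take the largest total dimension of a derived fibre of $\EE$ at a point of $M\times X$, and use semicontinuity.
\end{proof}

Since $C$ is independent of $H$, we may take $H^2$ large compared with it. On a fibre with $\NS(X_t)=\Z H$, write $c(F)=d(F)H$ and $\mu=d/\rk$. Let $\cP$ be the abelian category generated under extensions by the skyscraper sheaves and the objects $F[1]$, where $F$ is a $\mu$-stable bundle of slope $0$. Its objects are the two-term complexes with $\cH^0$ zero-dimensional and $\cH^{-1}$ either zero or torsion-free and $\mu$-semistable of slope $0$.

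\begin{lemma}\label{l:large}
Suppose that $\NS(X_t)=\Z H$ and $H^2>r^2C^2(v^2+2+2C^2)$. Let $E$ be an object of class $v$ on $X_t$ with $\End E=\C$, $\Ext^{<0}(E,E)=0$ and $\sum_i\rk\cH^i(E)\leq C$.
\begin{enumerate}
\item If $X$ is abelian or $r>(v^2)^2$, an odd shift of $E$ lies in $\cP$.
\item If $r>(v^2)^2$, an even shift of $E$ is an iterated extension of $\mu$-stable bundles with Mukai vectors in $\Q v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\beta\in\R$, let $A^i$ be the cohomology objects of $E$ in the tilt of the category of sheaves at slope $\beta$. We use the spectral sequence
\[E_2^{p,q}=\bigoplus_i\Ext^p(A^i,A^{i+q})\Longrightarrow\Ext^{p+q}(E,E)\]
as in Mukai's lemma (compare \cite{Muk87,HMS}). By Serre duality it is concentrated in $0\leq p\leq2$, so the column $p=1$ survives. The hypotheses on $E$ force $E_2^{1,q}=0$ for $q<0$. For $q=-1$ this uses the fact that $\id_E$ has non-zero image in $E_2^{0,0}$. By duality the same vanishing holds for $q>0$. Since $\langle v(A),v(A')\rangle\leq\dim\Ext^1(A,A')$ in any heart, we obtain
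\begin{equation}\label{e:mukai}
\langle v(A^i),v(A^j)\rangle\leq0\quad(i\neq j),\qquad
\Bigl(\sum_iv(A^i)\Bigr)^2\leq v^2+2.
\end{equation}

\smallskip\noindent\textbf{Claim 1.} \textit{For $\beta=0$, every $A^i$ lies in $\cP$.}

List the slope Harder--Narasimhan factors of the torsion-free parts of all the $\cH^i(E)$. Call them $F_j$, with ranks $r_j$ and slopes $\mu_j$. Let $\tau$ be the sum of the classes of the torsion parts. Choose a weighted median $\mu$ among the $\mu_j$, so that the factors of slope greater than $\mu$, and those of slope less than $\mu$, each account for at most half of the total rank. Put
\[f=\sum_{\mu_j=\mu}v(F_j),\qquad b=\tau+\sum_{\mu_j>\mu}v(F_j)-\sum_{\mu_j<\mu}v(F_j).\]
Taking $\beta=\mu$, and $\beta$ just below $\mu$, in \eqref{e:mukai} gives $(b\pm f)^2\leq v^2+2$. The Bogomolov inequality gives $f^2\geq-2C^2$. By the choice of $\mu$ there is $\lambda\in[-1,1]$ for which $b+\lambda f$ has rank zero, and
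\[(b+\lambda f)^2=\tfrac{1+\lambda}2(b+f)^2+\tfrac{1-\lambda}2(b-f)^2-(1-\lambda^2)f^2\leq v^2+2+2C^2.\]
On the other hand, this rank zero class has square $d^2H^2$, where
\[d=d(\tau)+\sum_jr_j|\mu_j-\mu|.\]
Each non-zero term here is at least $1/(rC)$. The bound on $H^2$ therefore forces $d=0$. So the torsion is zero-dimensional and all the $\mu_j$ are equal. They vanish because $c(v)=0$ and $r\neq0$.

\smallskip\noindent\textbf{Claim 2.} \textit{Suppose $r>(v^2)^2$ and let $L=\{u\in\widetilde H:c(u)=0\}$. Then $L$ has no class of square $-2$. If $u\in L$, and $u$ and $v-u$ both lie in the closed positive cone containing $v$, then $u\in\Q v$.}

The even hyperbolic lattice $L$ has a basis $\pt,e$ with $\langle\pt,e\rangle=m>0$ and $e^2=2s$. Write $v=ke+l\,\pt$. Then $r=|k|m$ and $v^2/2=k(ks+lm)$. So $|k|\leq v^2/2$ and $m>2v^2$.

A class $xe+y\,\pt$ of square $-2$ has $x(xs+ym)=-1$, which forces $s\equiv-1\pmod m$. Then $m$ divides $k+v^2/(2k)$. This is a non-zero integer of absolute value at most $v^2$, which is impossible.

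If $u\notin\Q v$ then $\langle u,v\rangle^2-u^2v^2\geq m^2$. The hypothesis on $u$ gives $u^2\geq0$ and $0\leq\langle u,v\rangle\leq v^2$, and so this is impossible too.

\smallskip
Under either hypothesis of (1), the generators of $\cP$ have classes in $L$ of non-negative square. They therefore lie in the closed positive cone containing $-v$, and hence so do the classes $v(A^i)$ for $\beta=0$. If two of the $A^i$ were non-zero, \eqref{e:mukai} would make all these classes proportional and isotropic, contradicting $v^2>0$. This proves (1). Part (2) follows by applying Claim 2 to the factors of a filtration by generators of $\cP$.
\end{proof}

\begin{prop}\label{p:good}
Suppose $r>(v^2)^2$ and $X$ has Picard number at least two. Let $M$ and $M'$ be Schur families of class $v$. Then $v$ is primitive. If $H^2$ is large enough, there are untwisted fibres $t_i\to0$ on which $M_{t_i}$ and $M'_{t_i}$ are both, up to even shifts, the moduli space of stable sheaves of class $v$ for one general polarization.
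\end{prop}

\begin{proof}
There are primitive ample classes of arbitrarily large square. Take one to which Lemma \ref{l:large} applies for both families, and let $t$ be very general. After an even shift, which is constant on the connected space $M_t$, each member $E$ has the following property.
\begin{itemize}
\item[$(\star)$] $E$ is a torsion-free sheaf, and each subsheaf $S$ with $c(S)\cdot H\geq0$ has class $\lambda v-\lambda'\pt$ with $\lambda,\lambda'\geq0$.
\end{itemize}
If $(\star)$ fails, it fails for a saturated subsheaf. Such subsheaves are bounded by Grothendieck's lemma, and the relative Quot scheme is proper. So $(\star)$ is an open condition. It therefore holds throughout $M_{t_i}$ and $M'_{t_i}$, up to even shifts, for a sequence of untwisted fibres $t_i\to0$.

On such a fibre, boundedness also shows that these sheaves are Gieseker semistable for every polarization close to $H$ (compare \cite[4.C]{HL}). Choose a general one. By Theorem \ref{t:sheaves}, the compact open family $M_{t_i}$ maps onto the coarse moduli space.

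If $v=kv_0$ with $v_0$ primitive and $k\geq2$, some member is then S-equivalent to $G^{\oplus k}$, where $G$ is stable of class $v_0$. That member has $G$ as both a subsheaf and a quotient, so it is not simple. Hence $v$ is primitive, and $M_{t_i}$ is the whole moduli space. The same applies to $M'_{t_i}$.
\end{proof}

We can always arrange $r>(v^2)^2$ by a derived equivalence. Indeed, $v^2>0$ implies that the Hilbert polynomial of $v$ is not constant. Twist until the Euler characteristic is large in absolute value. Then apply Mukai's transform \cite{Muk81}, or the spherical twist in $\OO_X$ on a K3 surface, and shift if necessary.

\begin{cor}\label{c:top}
The class $v$ of a Schur family is primitive, and conclusions (1) and (2) of Theorem \ref{t:sheaves} hold for Schur families. In those cases, for two Schur families of the same class, there is a parallel transport operator $H^2(K,\Z)\to H^2(K',\Z)$ which takes $\theta$ to $\theta'$.
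\end{cor}

\begin{proof}
The assertions are invariant under derived equivalences and under the deformations of Lemma \ref{l:deform}. So we may assume that $r>(v^2)^2$ and, after a first deformation, that the Picard number is at least two. Now apply Proposition \ref{p:good}.
\end{proof}

\section{Stability of the Families}

\begin{thm}\label{t:main}
Let $(M,\EE)$ be a Schur family of class $v$, with $v^2>0$, on a complex projective K3 or abelian surface $X$. Then $v$ is primitive, and there is a stability condition $\sigma$ such that $M$ is the moduli space of $\sigma$-stable objects of class $v$ and a fixed phase, with universal family $\EE$.

If $X$ is abelian, $\sigma\in\Stab^\dagger(X)$. If $X$ is a K3 surface, $\sigma$ is the image of a point of $\Stab^\dagger(X)$ under an autoequivalence acting trivially on cohomology.
\end{thm}

The case where $X$ is abelian and $v^2=2$ is treated separately in section \ref{s:abelian}. We exclude it for the rest of this section. The first step is to find the central charge.

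\begin{lemma}\label{l:ample}
For any Schur family there is a generic $w\in C^+\cap\Lambda$ with $\theta(w)$ ample. Every $w\in v^\perp\cap\Lambda$ with $\theta(w)$ ample lies in $C^+$. For generic rational $w$, the class $\theta(w)$ is ample on $M_w$.
\end{lemma}

\begin{proof}
By Corollary \ref{c:top}, an ample class on $M$ has the form $\theta(w)+\eta$ with $w\in\Lambda_\Q$ and $\eta\in\bigwedge^2H^1(M,\Q)$. So $\theta(w)|_K$ is ample.

Now let $w$ be any class with this last property. Then $w^2>0$. Parallel transport preserves the orientation of positive three-spaces defined by the symplectic form and a K\"ahler class \cite[\S4]{Mar11}. Comparing $M$ with a Bridgeland moduli space by Corollary \ref{c:top}, we see that $w\in C^+$. We can perturb it to be generic.

Next let $w$ be any generic rational class. On the space $K$ belonging to $M_w$, the classes $\theta(u)$ are nef for $u$ near $w$, and we have just seen that some $\theta(w')$ is ample. Writing $w=(w-\epsilon w')+\epsilon w'$ shows that $\theta(w)$ is ample there. This completes the K3 case.

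If $X$ is abelian, \eqref{e:det} shows that $J$ is isogenous to the Albanese variety of $M$. So $J\times K\to M$ is finite and surjective. Since $H^1(K)=0$, a class is ample as soon as its pullbacks to $J$ and to $K$ are ample. By Grothendieck--Riemann--Roch, the pullback of $\theta(w)$ to $J$ depends only on $v$ and $w$. Computing it on $M_w$ shows that it is positive on every curve in $J$, and so it is ample.
\end{proof}

Theorem \ref{t:main} now follows by applying the next result to $M$ and $M_w$.

\begin{thm}\label{t:compare}
Let $(M,\EE)$ and $(M',\EE')$ be Schur families of class $v$, where $v^2\geq4$ if $X$ is abelian. Suppose that $\theta(w)$ and $\theta'(w)$ are both ample for some $w\in v^\perp\cap\Lambda$. Then there are an isomorphism $M\cong M'$ and an autoequivalence $\Psi$ of $D(X)$, acting trivially on cohomology, which take $\EE$ to $\EE'$. If $X$ is abelian, $\Psi$ is an even shift.
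\end{thm}

Here, as usual, families are compared up to an identification of their twists on $M$.

On an abelian surface, we say that two Schur families \emph{agree} if they have the same members up to an even shift. On a K3 surface we use an apparently weaker relation. Write $W_{ij}$ for the pullbacks of $W$ to $M^3$. Composition of morphisms gives
\[\nu:W_{12}\otimes W_{23}\to W_{13}.\]
We say that the families \emph{agree} if there are an isomorphism $M\cong M'$ taking $\theta$ to $\theta'$, an identification of the two gerbes on $M$, and an isomorphism $W\cong W'$ taking $\nu$ to $\nu'$. The following two propositions are proved in sections \ref{s:K3} and \ref{s:abelian}.

\begin{prop}\label{p:limit}
In the situation of Theorem \ref{t:compare}, suppose $r>0$ and deform both families as in Lemma \ref{l:deform}. If $X$ is abelian, assume also that $w$ is generic and $c(w)\in\Q H$. If the families agree on untwisted fibres $t_i\to0$, then they agree on $X$.
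\end{prop}

\begin{prop}\label{p:morita}
Two Schur families on a K3 surface which agree differ by an autoequivalence acting trivially on cohomology.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:compare}]
We may assume $r>(v^2)^2$. It is enough to show that the families agree.

Suppose first that the Picard number is at least two. If $X$ is a K3 surface, choose any $H$ with $H^2$ large. If $X$ is abelian, note that the projection of $w$ to the hyperbolic plane spanned by $v$ and $\pt$ is orthogonal to $v$, and so has non-positive square. Hence $c(w)^2\geq w^2>0$, and one of $\pm c(w)$ is ample. We can perturb $w$ so that it is generic and the primitive ample class $H\in\Q\,c(w)$ has large square. In both cases the families agree, by Propositions \ref{p:good} and \ref{p:limit}.

If the Picard number is one, deform with $H$ the ample generator. The classes $\theta(w)$ and $\theta'(w)$ remain ample. By the first case, the families agree on the fibres of higher Picard number. These accumulate at $0$, so Proposition \ref{p:limit} applies again.
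\end{proof}

\section{The Limit on a K3 Surface}\label{s:K3}

Let $M$ be an irreducible symplectic manifold of dimension $2n$. Each finite-dimensional representation of $\Sp(2n,\C)$ gives a bundle on $M$ associated with $T_M$. By Bochner's principle, the holomorphic sections of this bundle are exactly the invariant vectors \cite{Bea}. We apply this to leading terms along diagonals.

\begin{lemma}\label{l:bochner}
Let $\EE$ and $\EE'$ be Schur families on a twisted K3 surface, parametrized by the same irreducible symplectic variety $M$ of dimension $2n\geq4$ and twisted by the same gerbe on $M$.
\begin{enumerate}
\item $\Ext^{<0}(W,W')=0$ and $\dim\Hom(W,W')\leq1$. Non-zero maps $W\to W'$ and $W'\to W$, if both exist, are isomorphisms.
\item $\Ext^{<0}(W_{12}\otimes W_{23},W_{13})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A perfect complex of Tor-amplitude at least $k$ has no local cohomology below degree $k+c$ along a smooth stratum of codimension $c$. We use this in both parts.

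(1) The complex $W^\vee\otimes W'$ has amplitude at least $-2$, and $\Delta$ has codimension $2n\geq4$. So there are no negative Ext groups, and $\Hom(W,W')$ embeds in $\Hom(V,V')$.

A non-zero map has some order $d\in\Z$ along the exceptional divisor of Lemma \ref{l:basic}. Its leading term is a non-zero section of $\End(N)\otimes\OO(d)$ on $\PP(T_M)$. The bundle $N$ is the same for both families because their symplectic forms are proportional.

By Bochner's principle, this section comes from an $\Sp(2n)$-invariant section on $\PP^{2n-1}$. The stabilizer of a line contains $\C^*\times\Sp(2n-2)$. The first factor acts trivially on $N$ and with weight $-d$ on $\OO(d)$. The second acts irreducibly on $N$. Therefore $d=0$ and the leading term is a scalar.

So a map is determined by this scalar, and the scalars multiply under composition. Applying this also to $\End W$ and $\End W'$ proves (1).

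(2) The complex $W_{12}^\vee\otimes W_{23}^\vee\otimes W_{13}$ is a bundle in degree $-1$ where the three points are distinct. It has amplitude at least $-2$ where exactly two coincide, which is in codimension $2n$. It has amplitude at least $-4$ on the small diagonal, which has codimension $4n$. It therefore suffices to show that $V_{12}^\vee\otimes V_{23}^\vee\otimes V_{13}$ has no non-zero algebraic section over the locus of distinct points.

Blow up the small diagonal. The exceptional divisor is $\PP(T_M\oplus T_M)$, where $[\eta:\zeta]$ records the first order differences $x_2-x_1$ and $x_3-x_2$. Near the open set where $\eta$, $\zeta$ and $\eta+\zeta$ are non-zero, the three maps to the blow-up of $M\times M$ are regular. A non-zero section would have a non-zero leading term on this open set, with values in
\[N_\eta^\vee\otimes N_\zeta^\vee\otimes N_{\eta+\zeta}\otimes\OO(d)\]
for some $d$. The complement of the open set has codimension at least two in each fibre over $M$. So the fibrewise sections form a finite-dimensional representation, and Bochner's principle makes the leading term invariant.

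Now take $\eta,\zeta$ with $\omega(\eta,\zeta)\neq0$. Consider the element of $\Sp(2n)$ which is $1$ on their span and $-1$ on its orthogonal complement. It fixes $[\eta:\zeta]$, acts trivially on $\OO(d)$ there, and acts by $-1$ on each of the three other factors. So an invariant section vanishes at all such points, and is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:limit} for K3 surfaces]
The map $\theta'\theta^{-1}$ is a parallel transport operator and a Hodge isometry, and it takes an ample class to an ample class. By the Torelli theorem \cite[Theorem 1.3]{Mar11}, it is induced by an isomorphism $M\cong M'$. The period maps of $\M$ and $\M'$ coincide at the $t_i$, and hence on $B$. By local Torelli, the isomorphism extends to $\M\cong\M'$. On each $M_{t_i}$ it is the given isomorphism, because automorphisms of a deformation of $\Hilb^nX$ act faithfully on $H^2$ (see \cite{Bea2} and \cite[Theorem 2.1]{HT}).

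Choose a section $y$ of $\M\to B$. The determinant of $W(y,-)$ is a twisted line bundle of weight $-v^2$, and so it reduces the gerbe of $\EE$ to a $\mu_{v^2}$-gerbe. Do the same for $\EE'$. The two $\mu_{v^2}$-gerbes are isomorphic on $M_{t_i}$, and hence on $\M$, which retracts onto that fibre. Fix an isomorphism. Since the fibres are simply connected, it restricts to the given identification on every $M_{t_i}$.

We can now compare $W$ and $W'$ on $\M\times_B\M$. By Lemma \ref{l:bochner}(1) and semicontinuity, $\Hom(W_t,W'_t)$ and $\Hom(W'_t,W_t)$ are one-dimensional for every $t\in B$. So they form line bundles on $B$, and a generating section gives an isomorphism $s:W\to W'$. Rescale $s$ by a unit on $B$ so that its restriction to the diagonal preserves the identity endomorphism. An isomorphism compatible with composition has this property, so $s_{t_i}$ is the given isomorphism.

Consider the difference $\nu-s^{-1}\nu'(s\otimes s)$. By Lemma \ref{l:bochner}(2), the direct image on $B$ of $W_{12}^\vee\otimes W_{23}^\vee\otimes W_{13}$ is represented by vector bundles in non-negative degrees. The difference is a section of the kernel of the first differential. It vanishes at every $t_i$, so it is zero. Restricting to $t=0$ shows that the families agree.
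\end{proof}

\begin{proof}[Proof of Proposition \ref{p:morita}]
We follow the reconstruction in \cite{MaMe}, and regard functors and adjunctions as given by kernels, as in \cite{CW}. Let $\Phi,\Phi':D(M)\to D(X)$ be the transforms defined by $\EE$ and $\EE'$, where $D(M)$ is suitably twisted. Let $\Phi^R$ and $\Phi'^R$ be their right adjoints.

The monad $T=\Phi^R\Phi$ has kernel $W[2n]$, up to the order of the factors. Its multiplication is $\nu$ followed by the trace along the middle factor of $M^3$. Its unit is determined by its multiplication. Since the families agree, we may identify $T$ with $\Phi'^R\Phi'$.

\smallskip\noindent\textbf{Claim.} \textit{The counit $\Phi\Phi^R\to\OO_\Delta$ has a section in $D(X\times X)$.}

We need $\Hom(\OO_\Delta,\Phi\Phi^R)\to\Hom(\OO_\Delta,\OO_\Delta)=\C$ to be non-zero. By Serre duality and adjunction, this says that the natural map
\[\Ext^4(\OO_\Delta,\OO_\Delta)\to\Ext^4(\EE,\EE)\]
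is non-zero. Let $\gamma$ generate $H^2(\OO_X)$, and multiply it by the square of the universal Atiyah class, $\OO_\Delta\to\Delta_*\Omega^2_X[2]\cong\OO_\Delta[2]$. The product acts on $\EE$ as $\gamma$ times the square of the Atiyah class in the $X$ direction. Untwist $\EE$ by a twisted bundle on $M$, take the trace, and integrate over $X$. The result is a non-zero multiple of $\theta(\gamma)\in H^2(\OO_M)$. This is non-zero by Corollary \ref{c:top}, which proves the claim.

\smallskip
An adjunction between idempotent-complete additive categories whose counit has a natural section is monadic \cite[\S2]{BDS}. So composition with $\Phi^R$ is an equivalence from $D(X\times X)$ to the category of $T$-modules in $D(X\times M)$. The same holds for $\Phi'^R$. Hence there are kernels $\Psi$ and $\Psi'$ with
\[\Phi^R\cong\Phi'^R\Psi,\qquad\Phi'^R\cong\Phi^R\Psi'\]
as $T$-modules. Then $\Phi^R\Psi'\Psi\cong\Phi^R$ as $T$-modules, so $\Psi'\Psi\cong\id$. Likewise $\Psi\Psi'\cong\id$. Taking left adjoints gives $\Phi'\cong\Psi\Phi$.

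Finally, $\Psi$ fixes $v$, and $\theta'\Psi=\theta=\theta'$ on $v^\perp$. So it acts trivially on cohomology.
\end{proof}

\section{The Limit on an Abelian Surface}\label{s:abelian}

Now let $X$ be abelian. We first examine the general member of a Schur family. If $v^2=2$, then \eqref{e:det} and Lemma \ref{l:basic} show that $M$ is a single orbit of $J$. So $b_1(M)=8$ in this case, as in the others.

We recall from \cite{MYY,Y16} that the stable objects of a primitive isotropic class $u$ and fixed phase are shifts of semihomogeneous sheaves, parametrized by an abelian surface. The resulting twisted equivalence takes the semistable objects of class $mu$ to the sheaves of length $m$. In particular, these objects deform to sums of $m$ distinct stable objects.

\begin{lemma}\label{l:general}
Let $w$ be generic and rational. Suppose that the general member $E$ of a Schur family is not $\sigma_w$-stable. Then its Harder--Narasimhan filtration is a triangle $F_1\to E\to F_2$ with $v(F_i)=m_iu_i$, where the $u_i$ are isotropic and
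\[\langle u_1,u_2\rangle=1,\qquad\min(m_1,m_2)=1,\qquad\langle w,u_1\rangle\leq0.\]
If $m_2=1$, an equivalence with another abelian surface takes $u_1$ to $-\pt$ and $E$ to $\I_Z\otimes P$, where $Z$ has length $m_1$ and $P$ is a flat line bundle. If $m_1=1$, the same holds for the dual family, with $u_2^\vee$ and $m_2$ in place of $u_1$ and $m_1$.
\end{lemma}

\begin{proof}
Over a dense open set $U\subset M$, the Harder--Narasimhan factors $F_1,\dots,F_k$ vary in families \cite{AP,Toda}. Here $k\geq2$ and the phases decrease. For $i<j$, Serre duality gives $\Ext^{\geq2}(F_j,F_i)=0$. By base change and induction on $k$, any small deformations of the factors therefore lift to a deformation of $E$, and this stays in $U$.

In particular, we can move the factors independently by elements of $J$. The map
\[(a(F_1),\dots,a(F_k)):U\to(X\times\hat X)^k\]
factors through the Albanese variety of $M$, which has dimension $4$. By \eqref{e:det}, $k=2$ and both classes are isotropic. Write them as $m_iu_i$ with $u_i$ primitive, and put $q=\langle u_1,u_2\rangle$. Then $v^2=2m_1m_2q$. By deforming again, we see that for general $E$ each $F_i$ is a sum of $m_i$ distinct stable objects.

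For $j\leq0$, the map $\Ext^j(F_2,F_1)\to\Ext^j(E,E)$ is injective, because $\Ext^{j-1}(F_2,F_2)$ and $\Ext^{j-1}(F_1,E)$ vanish. Its image consists of elements of square zero, so it is zero. Hence $\dim\Ext^1(F_2,F_1)=m_1m_2q$. The automorphisms of the factors, modulo scalars, form a torus of dimension $m_1+m_2-1$. It acts freely on the classes of simple extensions. Counting parameters gives
\[2m_1m_2q+2\leq2(m_1+m_2)+m_1m_2q-(m_1+m_2-1).\]
So $q=1$ and $\min(m_1,m_2)=1$.

Since $\Hom(F_1,F_2[1])\neq0$, the phases differ by at most $1$. As $Z_w(E)=-1$, it follows that $\langle w,v(F_1)\rangle=\operatorname{Im}Z_w(F_1)\leq0$.

Suppose $m_2=1$. The moduli space of class $u_1$ is fine because $q=1$, and the associated equivalence takes $F_1$ to $\OO_Z[-1]$. It takes $F_2$ to a shifted semihomogeneous sheaf $L$ with $\RHom(L,\OO_z)=\C$ for $z\in Z$. So $L$ is a line bundle. Since $E$ is simple, it goes to $L\otimes\I_Z$. A twist makes $L$ flat. The case $m_1=1$ is dual.
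\end{proof}

This already proves Theorem \ref{t:main} when $v^2=2$. The general member is either $\sigma_w$-stable or equivalent to the Gieseker stable sheaf $\I_z\otimes P$. In both cases it is stable for a generic stability condition, and this lies in $\Stab^\dagger(X)$ by \cite[Theorem 3.15]{HMS}. All the members are then stable, since they form one orbit of $J$, and they fill the connected moduli space.

For $v^2\geq4$, ampleness rules out the situation of Lemma \ref{l:general}.

\begin{lemma}\label{l:sign}
Suppose a Schur family has a member $\I_Z\otimes P$, where $Z$ has length $m\geq2$ and $P$ is flat. If $\theta(w)$ is ample, then $\langle w,-\pt\rangle>0$.
\end{lemma}

\begin{proof}
Here $r=1$, so the deformations of section \ref{s:deform} are untwisted. After at most two of them, as small as we like, we reach a surface $Y$ to which Lemma \ref{l:large}(1) applies. The deformed family $M_Y$ still has a member of the form $\I_Z\otimes P$.

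Objects of $\cP[-1]$ have Tor-amplitude in $[-1,1]$, so the shift in Lemma \ref{l:large} is locally constant. Hence every member $E$ of $M_Y$ lies in $\cP[-1]$. If $\cH^1(E)\neq0$, then $E$ has a quotient $\OO_z[-1]$ in this category. By translating, we find a member $\I_Z\otimes P$ with $z\in Z$. The composite
\[E\twoheadrightarrow\OO_z[-1]\hookrightarrow\I_Z\otimes P\]
is neither zero nor invertible, contradicting Schur's lemma. So all the members are torsion-free sheaves, and $M_Y=\Hilb^mY\times\hat Y$.

Let $R\subset M_Y$ be a general line contracted by the Hilbert--Chow morphism. The family on $R$ is an extension of a constant sheaf by $\OO_R(1)\boxtimes\OO_z[-1]$, so $\theta(w)\cdot R=\langle w,-\pt\rangle$. A K\"ahler form on $M$ in the class $\theta(w)$ tames all nearby complex structures. So this number is positive.
\end{proof}

\begin{cor}\label{c:general}
If $v^2\geq4$, $w$ is generic and rational, and $\theta(w)$ is ample, then the general member of the family is $\sigma_w$-stable.
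\end{cor}

\begin{proof}
Otherwise Lemma \ref{l:general} applies. If $m_2=1$, Lemma \ref{l:sign} gives $\langle w,u_1\rangle>0$. If $m_1=1$, apply it to the dual family, whose Mukai homomorphism takes $-w^\vee$ to $\theta(w)$. This gives $\langle w,u_2\rangle<0$, and so again $\langle w,u_1\rangle>0$. Both conclusions contradict Lemma \ref{l:general}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:limit} for abelian surfaces]
The shifts relating the two families at the $t_i$ are bounded. After passing to a subsequence and shifting $\EE'$, we may assume that they are zero. Put
\[\Gamma=\{(x,x')\in\M\times_B\M':E_x\cong E'_{x'}\}.\]
This is a fibre product over an algebraic space, so it is analytically constructible. It is the graph of an isomorphism between open subsets of $\M$ and $\M'$ which contain the fibres over the $t_i$. Its closure is therefore a bimeromorphic correspondence. After shrinking $B$, the complement $S\subset\M$ of the projection of $\Gamma$ is an analytic subset of the central fibre.

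\smallskip\noindent\textbf{Claim 1.} \textit{$\Gamma$ extends to an isomorphism $\M\cong\M'$, and $S$ has codimension at least two in $\M$.}

Both total spaces have trivial canonical bundle, so the correspondence is an isomorphism in codimension one. In particular, its closure contains a pair $(x,x')$ with $x$ general in $M$ and $x'$ general in $M'$. By semicontinuity, there are non-zero maps in both directions between $E_x$ and $E'_{x'}$. These objects are $\sigma_w$-stable by Corollary \ref{c:general}, so they are isomorphic. Hence $S\neq M$.

Let $G$ be the restriction of $\EE$ to a section of $\M\to B$. Since $c(w)\in\Q H$, a positive multiple of $w$ has the form $\sum_{j=0}^2n_jv(G(jH))$ with $n_j\in\Z$. Then
\[\bigotimes_j\det\RHom(G(jH),\EE)^{-n_j}\]
is an untwisted, relatively ample line bundle on $\M$. The same formula gives one on $\M'$, and the two are isomorphic over $\Gamma$. So their section algebras over $B$ coincide, which proves the claim.

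\smallskip\noindent\textbf{Claim 2.} \textit{$S$ is empty.}

Identify $\M$ with $\M'$ and suppose $x\in S$. Choose the section defining $G$ to avoid $S$. By Lemma \ref{l:basic}(3), all the flat twists of the fibres of $G$ belong to both families. So they are parametrized by points outside $S$, and $x$ has a polydisc neighbourhood $U\subset\M$ containing none of these points.

Trivialize the gerbes on $U$. The spaces $\Hom(E_y,E'_y)$ form a line bundle on $U\setminus S$. It extends to a coherent sheaf on $U$, so it is trivial. Hence there is an isomorphism $f:\EE\to\EE'$ over $U\setminus S$.

The complexes $G^\vee\otimes\EE$ and $G^\vee\otimes\EE'$ on $U\times_B\X$ are untwisted. By Schur's lemma and Serre duality, their relative Mukai transforms are vector bundles on $U\times_B\hat\X$, placed in degree one. The transform of $\id\otimes f$ therefore extends across $S$ by Hartogs' theorem. Transforming back, we see that $\id\otimes f$ extends.

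Now tensor with $G$ and compose with the identity section and the trace of $G\otimes G^\vee$. This extends $rf$, and hence $f$, to $U$. The same argument extends $f^{-1}$. Endomorphisms of $\EE$ and $\EE'$ over $U$ are functions on $U$, so the two extensions are mutually inverse. Thus $E_x\cong E'_x$, which is a contradiction.
\end{proof}

Theorems \ref{t:compare} and \ref{t:main} are now proved.

\section{Consequences and Examples}

\subsection{A converse to the Positivity Lemma}
Bayer and Macr\`i \cite{BMa} show that stability makes $\theta(w)$ positive. Lemma \ref{l:ample} and Theorem \ref{t:compare} give the reverse implication.

\begin{cor}
Let $(M,\EE)$ be a Schur family, with $v^2\geq4$ if $X$ is abelian. Let $w$ be generic and rational, and suppose that $\theta(w)$ is ample. Then every $E_x$ is stable for one stability condition with central charge $Z_w$. If $X$ is abelian, this condition is $\sigma_w$.
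\end{cor}

\subsection{Other notions of stability}
Take any notion of stability on $D(X)$ for which Schur's lemma holds. It might be polynomial stability, or a Bridgeland stability condition in an arbitrary component of the stability manifold. Theorem \ref{t:main} applies to every smooth projective component of dimension $v^2+2\geq4$ of its moduli spaces of stable objects. So any two such families of class $v$ are related, universal objects included, by wall-crossing in $\Stab^\dagger(X)$ and by autoequivalences acting trivially on cohomology. On a principally polarized abelian surface this covers the classes $(1,2\ell,4-m)$ of \cite{MM} for every $m\geq1$: the chambers of the stability manifold account for all their Schur families.

\subsection{The hypotheses of Theorem \ref{t:compare}}
The variety $M$ alone does not determine the family. On an abelian surface, the objects $\I_Z\otimes P$ and their derived duals form different Schur families of the same class, both parametrized by $\Hilb^mX\times\hat X$. For $m\geq2$ they have no ample class $\theta(w)$ in common.

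For $m=1$, the proof of Lemma \ref{l:ample} shows that every generic rational $w\in C^+$ gives an ample class for both families. So the condition $v^2\geq4$ is needed.

On a K3 surface, the square of the spherical twist in $\OO_X$ changes the family of ideal sheaves by more than a shift, without changing $v$ or $\theta$. So the autoequivalence is needed as well.

\end{document}
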